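\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,mathtools,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\lin}{\operatorname{lin}}

\begin{document}

\title{On singular foliations near a given leaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the smooth germs of singular foliations along an embedded leaf, with no hypothesis on the leaf, the codimension or the transverse model. Each transverse model determines a finite-dimensional Lie group $J$, and the germs with that model correspond to the principal $J$-bundles over the leaf. We also show that compact subgroups of $J$ lift to groups of diffeomorphisms. It follows that a singular foliation is smoothly linearizable around every embedded leaf with compact holonomy group. It also follows that representations of the fundamental group give the full classification exactly when the transverse model contains no generator of a circle action.
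\end{abstract}

\section{Introduction}

Near an embedded leaf, a regular foliation can be reconstructed from its holonomy \cite{Hae}. For the purposes of noncommutative geometry, Androulidakis and Skandalis \cite{AS} attached a holonomy groupoid to every singular foliation, that is, to every locally finitely generated involutive module $\F$ of compactly supported vector fields. This article determines what holonomy says about such a module near a leaf.

Near a point of a leaf $L$ of codimension $d$, the foliation is the product of $L$ with a germ $\T$ of a foliation of $\R^d$ vanishing at $0$. The isomorphism class of $\T$, called the \emph{transverse model}, is constant along $L$. Francis \cite{Fra} solved the classification problem for $d=1$ and $\T=\langle y^k\frac{d}{dy}\rangle$, $k\geq2$. He showed that the germs along $L$ correspond to the conjugacy classes of homomorphisms $\pi_1(L)\to J^{k-1}$, where $J^r$ is the group of $r$-jets of diffeomorphisms fixing $0$. For general models, Fischer and Laurent-Gengoux \cite{FLG} classified the \emph{infinite jets} along $L$.

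Infinite jets do not decide the smooth problem. In polar coordinates on $\R^2$, consider the models generated by
\begin{equation}\label{spiral}
\partial_\vartheta\qquad\text{and}\qquad\partial_\vartheta+e^{-1/r^2}r\partial_r .
\end{equation}
They have the same Taylor series. Along the leaf $S^2$, the first is the transverse model of infinitely many different germs, while the second occurs only for the product (Example~\ref{spiralex}).

The group that sees this difference is
\[ J=J(\T)\coloneqq\Aut(\T)/N, \]
where $N$ consists of the time-one flows of time-dependent vector fields in $I\T$, and $I$ is the ideal of functions vanishing at $0$. It is a Lie group of dimension $\dim\T/I\T$, which may have uncountably many components. We write $J_0$ for its identity component and $\Out(\T)\coloneqq J/J_0$. Table~\ref{table} gives examples, with $\X$ denoting all germs of vector fields.

\begin{table}[ht]
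\centering
\begin{tabular}{l|l|l}
Model $\T$ & Underlying group of $J$ & Identity component $J_0$\\ \hline
$0$ & germs of diffeomorphisms & trivial\\
$I\X$ & $\mathrm{GL}(d,\R)$ & $\mathrm{GL}^+(d,\R)$\\
$I^k\X$, $k\geq2$ & $k$-jets of diffeomorphisms & a vector group
\end{tabular}
\caption{The groups of some transverse models.}\label{table}
\end{table}

A foliation with leaf $L$ and model $\T$ has a canonical principal $J$-bundle $P(\F)\to L$, whose components are copies of a source fiber of the holonomy groupoid. Our main result is that this invariant is complete and takes every value.

\begin{thm*}[Theorems~\ref{complete} and \ref{range}]
Let $L$ be any connected manifold and $\T$ any transverse model. Then $\F\mapsto P(\F)$ is a bijection between
\begin{enumerate}
\item germs of smooth singular foliations with embedded leaf $L$ and transverse model $\T$, up to diffeomorphisms fixing $L$ pointwise, and
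\item principal $J(\T)$-bundles over $L$, up to isomorphism.
\end{enumerate}
\end{thm*}

We do not assume that $L$ is compact, that $\T$ has analytic generators, or that $\F$ comes from a Lie algebroid. To turn the classification into normal forms, one must realize subgroups of $J$ by actual diffeomorphisms. This is the analytic part of the article.

\begin{thm*}[Theorem~\ref{lift}]
Every homomorphism from a compact Lie group to $J(\T)$ lifts to a smooth action by automorphisms of $\T$ whose infinitesimal generators belong to $\T$.
\end{thm*}

As a first consequence, we find the exact range of models for which Francis's theorem holds. The monodromy of $P(\F)/J_0$ is a conjugacy class $h(\F)$ of homomorphisms $\pi_1(L)\to\Out(\T)$. A \emph{rotation} is a nonzero germ of vector field, vanishing at $0$, whose time-one flow is the identity.

\begin{thm*}[Theorem~\ref{monodromy}]
The invariant $h(\F)$ classifies the germs with model $\T$ along every $L$ if and only if $\T$ contains no rotation. In that case it takes every value. This applies to all models in codimension one, and to all models vanishing to second order, including those with flat generators.
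\end{thm*}

The second consequence is a Reeb stability theorem for singular foliations.

\begin{thm*}[Theorem~\ref{reeb}, Corollary~\ref{levi}]
A singular foliation is smoothly linearizable around any embedded leaf whose holonomy group is compact. In particular, it is linearizable at any zero-dimensional leaf whose isotropy Lie algebra is semisimple of compact type.
\end{thm*}

\vspace{\baselineskip}\noindent\textbf{Relation to other work.}
The smooth classification for the models $I^k\X$ is due to Francis \cite{Fra} for $d=1$ and, independently, to Bischoff, del Pino and Witte \cite{BPW} for all $d$. Our construction of $P(\F)$ from submersions is modelled on that of \cite{Fra}. Laurent-Gengoux and Ryvkin \cite{LGR}, extending work of Cerveau \cite{Cer}, proved formal Levi decompositions and formal triviality along simply connected leaves with quadratic model. The closest precedent for our main theorem is the formal classification by principal bundles in \cite{FLG}, where extensions beyond the formal setting are anticipated under analyticity or compactness assumptions. The case of models vanishing to second order in Theorem~\ref{monodromy}, and Corollary~\ref{linred}, are smooth counterparts of results in \cite{FLG}.

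The quotient defining $J$ was introduced by Androulidakis and Zambon \cite{AZ} under the name of holonomy transformations. Its smoothness is in essence Debord's theorem \cite{Deb}, and we use her idea of bounding periods. The paper \cite{AZ} asks what role the holonomy group plays in linearization. It shows that a foliation comes from a Lie groupoid proper at the leaf if and only if it is linearizable \emph{and} has compact holonomy group. Theorem~\ref{reeb} shows that the second condition implies the first. Related recent results are the Morita invariance of linearizability \cite{Zam} and Reeb stability for singular Riemannian foliations \cite{MRS}.

Correcting an approximate homomorphism by repeated averaging goes back to Grove, Karcher and Ruh \cite{GKR}, and was used for proper Lie groupoids by Zung \cite{Zung}. For Poisson structures and Lie algebroids, the analogues of Corollary~\ref{levi} are due to Conn \cite{Conn} and to Monnier and Zung \cite{MZ}. Those arguments use a groupoid or algebroid structure that we do not have. Our substitute is Lemma~\ref{fibers}, which allows one to average different presentations of a single diffeomorphism.

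\vspace{\baselineskip}\noindent\textbf{Structure of article.}
Section~\ref{sec:prelim} collects background. Section~\ref{sec:flows} studies flows in a transverse model, and Section~\ref{sec:group} constructs $J$. The bundle $P(\F)$ is defined in Section~\ref{sec:bundle}, and the classification is proved in Sections~\ref{sec:complete} and \ref{sec:range}. Section~\ref{sec:lift} proves the lifting theorem, which is applied in Sections~\ref{sec:reduce} and \ref{sec:lin}.

\section{Preliminaries}\label{sec:prelim}

This section fixes conventions and states the results we quote.

\subsection{Manifolds, germs and sheaves}

Manifolds and Lie groups are smooth and metrizable, but may have uncountably many components. If $S\subseteq M$ is a submanifold, the germs along open subsets of $S$ of sections of a sheaf on $M$ form a sheaf on $S$ \cite[II.3.3]{God}. We apply this to maps and to foliations. Our gluing arguments rest on the following variant of the theory of soft sheaves.

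\begin{defn}
A sheaf of sets \textbf{admits interpolation} over an open set $U$ if, given an open $W\subseteq U$, sections $\sigma_0,\sigma_1$ over $W$ and a smooth $\chi:W\to[0,1]$, there is a section over $W$ that equals $\sigma_i$ on the interior of $\chi^{-1}(i)$ for $i=0,1$.
\end{defn}

\begin{lemma}\label{patch}
Suppose a manifold $S$ is covered by open sets over each of which a given sheaf has a section and admits interpolation. Then the sheaf has a global section.
\end{lemma}
\begin{proof}
We may take $S$ connected. Choose such open sets $U_1,U_2,\ldots$, with sections $\sigma_i$, and compact sets $C_i\subseteq U_i$ whose interiors cover $S$. Suppose $\tau$ is a section on a neighbourhood $V$ of $D=C_1\cup\dots\cup C_{i-1}$. Choose $\chi:S\to[0,1]$ supported in $V$ and equal to $1$ near $D$. On $V\cap U_i$, interpolate from $\sigma_i$ to $\tau$ using $\chi$. The result glues with $\sigma_i$ on $U_i\setminus\operatorname{supp}\chi$ and with $\tau$ on the interior of $\chi^{-1}(1)$. We obtain a section near $D\cup C_i$ that equals $\tau$ near $D$. Continuing by induction gives a global section.
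\end{proof}

\subsection{Foliations and transverse models}

A \textbf{transverse model} is a finitely generated involutive module $\T$ of germs at $0\in\R^d$ of vector fields vanishing at $0$. Its \textbf{isotropy Lie algebra} is $\g=\T/I\T$. The group of germs of diffeomorphisms fixing $0$ and preserving $\T$ is denoted $\Aut(\T)$. For a submersion $p$, the pullback $p^{-1}(\T)$ is generated by the vector fields that project to elements of $\T$.

\begin{defn}
Let $L\subseteq M$ be an embedded submanifold and $\F$ a foliation defined near $L$. A \textbf{$\T$-submersion} at $x\in L$ is a germ of submersion $p:(M,x)\to(\R^d,0)$ with $p^{-1}(0)=L$ and $p^{-1}(\T)=\F$ as germs. If one exists at every $x\in L$, we call $\F$ a \textbf{$\T$-foliation along $L$}.
\end{defn}

By the splitting theorem \cite[Proposition~1.12]{AS}, a foliation is a $\T$-foliation along each embedded leaf, for some $\T$. Conversely, if $\F$ is a $\T$-foliation along a connected $L$, then $L$ is a leaf of its restriction to a small neighbourhood. A leaf that is only immersed can be treated by pulling $\F$ back to a neighbourhood of the zero section of its normal bundle.

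\subsection{The holonomy groupoid}

We use the following description, taken from \cite[Sections~2 and 3]{AS} and \cite[Section~2]{Fra}. Let $Y_1,\ldots,Y_m$ represent a basis of $\F/I_x\F$.
\begin{itemize}
\item[(H1)] The full holonomy groupoid $G_{\mathrm{full}}(\F)$ consists of germs of local automorphisms of $\F$, modulo null germs. A germ at $x$ is null if it has the form $z\mapsto\exp(\sum\xi_i(z)Y_i)(z)$ with $\xi$ smooth and $\xi(x)=0$.
\item[(H2)] If $\theta$ has target $x$, the sets $\{\exp(\sum\xi_iY_i)\circ\theta:\xi\in\R^m,\ |\xi|<\epsilon\}$ give a neighbourhood basis at $\theta$ in its source fiber.
\item[(H3)] The source fibers of the holonomy groupoid $G(\F)$ are the components of the units in the source fibers of $G_{\mathrm{full}}(\F)$.
\end{itemize}
The \textbf{holonomy group} at $x$ is the isotropy group $G(\F)_x^x$.

\subsection{Lie groups and bundles}

Structure groups act on the left. We write $[\pi_1(L),\Gamma]$ for the set of conjugacy classes of homomorphisms. When $\Gamma$ is discrete and $L$ is connected, this set classifies principal $\Gamma$-bundles over $L$.
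\begin{itemize}
\item[(L1)] A Lie group $H$ with finitely many components has a maximal compact subgroup $K$, and $H/K$ is diffeomorphic to a Euclidean space \cite[Chapter~XV]{Hoc}. Hence every principal $H$-bundle reduces to $K$.
\item[(L2)] A homomorphism of Lie groups that is a homotopy equivalence induces a bijection on isomorphism classes of principal bundles over any manifold. This is a standard consequence of the theory of classifying spaces \cite[Chapter~4]{Hus}.
\end{itemize}

\subsection{Estimates}

Let $\|\cdot\|_r$ denote the $C^r$ norm on a product of compact manifolds and closed balls. The following inequalities hold for $r\geq1$; see \cite[Part~II, Section~2]{Ham} or \cite[Appendix~A]{Hor}. The constants depend on $r$, on the domains, and on the $C^1$ bounds assumed.
\begin{itemize}
\item[(T1)] $\|F\|_r\leq C\|F\|_0^{1/2}\|F\|_{2r}^{1/2}$.
\item[(T2)] If $F$ and $\Gamma$ are bounded in $C^1$, then $\|F\circ\Gamma\|_r\leq C(1+\|F\|_r+\|\Gamma\|_r)$.
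\item[(T3)] If $\Gamma$ and $\Gamma^{-1}$ are bounded in $C^1$, then $\|\Gamma^{-1}\|_r\leq C(1+\|\Gamma\|_r)$.
\end{itemize}

\section{Local results on flows}\label{sec:flows}

From now on, $\T$ is a fixed transverse model. In this section we express compositions of its flows as single flows. The main result is Lemma~\ref{fibers}.

Choose $X_1,\ldots,X_n\in\T$ representing a basis of $\g$. They generate $\T$ by Nakayama's lemma. For $\lambda\in\R^n=\g$, put
\[ X_\lambda=\textstyle\sum\lambda_iX_i,\qquad e_\lambda=\exp(X_\lambda),\qquad\lambda\cdot y=e_\lambda(y). \]
Thus $\lambda\cdot0=0$. If $f$ is a germ of map $\R^d\to\R^n$, then
\begin{equation}\label{minimal}
X_{f(y)}(y)\equiv0\quad\Longrightarrow\quad f(0)=0 .
\end{equation}
Choose antisymmetric bilinear maps $c_y$, smooth in $y$, with $[X_\lambda,X_\mu](y)=X_{c_y(\lambda,\mu)}(y)$. Throughout this section, points of $\R^d$ and vectors in $\R^n$ are understood to be sufficiently small.

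\begin{lemma}\label{variation}
There are smooth invertible matrices $A(\lambda,y)$ and $B(\lambda,y)$ such that
\[ De_\lambda(y)X_\mu(y)=X_{A(\lambda,y)\mu}(\lambda\cdot y),\qquad
\tfrac{d}{dt}\big|_{t=0}(\lambda+t\nu)\cdot y=X_{B(\lambda,y)\nu}(\lambda\cdot y). \]
Moreover $B(0,y)=1$, $B(\lambda,y)\lambda=\lambda$ and $A(\lambda,0)=\exp(-\operatorname{ad}\lambda)$.
\end{lemma}
\begin{proof}
Let $\gamma(t)=(t\lambda)\cdot y$. For a curve $m(t)$ in $\R^n$, the vector $v(t)=X_{m(t)}(\gamma(t))$ satisfies
\[ \dot v-DX_\lambda(\gamma)v=X_{\dot m+c_\gamma(\lambda,m)}(\gamma). \]
So if $\dot m+c_\gamma(\lambda,m)=\nu$ and $m(0)=\mu$, then $v$ solves the variational equation of $\gamma$ for the variation $X_\mu(y)$ of $y$ and the variation $\nu$ of $\lambda$. Define $A$ and $B$ by $m(1)=A\mu+B\nu$. Both are the identity when $\lambda=0$. For $\mu=0$ and $\nu=\lambda$, the solution is $m(t)=t\lambda$. Finally, $c_0$ is the bracket of $\g$.
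\end{proof}

\begin{lemma}\label{pathlift}
Suppose $\dot\gamma(t)=X_{a(t)}(\gamma(t))$ on $[0,1]$ and $\gamma(0)=\lambda_0\cdot y$. Then $\gamma(t)=\lambda(t)\cdot y$, where
\[ \dot\lambda=B(\lambda,y)^{-1}a(t),\qquad\lambda(0)=\lambda_0. \]
In particular, $\lambda(t)$ depends smoothly on any parameters.
\end{lemma}
\begin{proof}
By Lemma~\ref{variation}, the two curves solve the same initial value problem.
\end{proof}

\begin{defn}
We write $\lambda\mapsto\mu*_y\lambda$ for the time-one flow of the vector field $\lambda\mapsto B(\lambda,y)^{-1}\mu$ on $\R^n$.
\end{defn}

This product is smooth in $(\mu,\lambda,y)$. It need not be associative, but it satisfies
\begin{gather}
(\mu*_y\lambda)\cdot y=\mu\cdot(\lambda\cdot y),\qquad \mu*_y((-\mu)*_y\lambda)=\lambda,\label{star1}\\
\lambda*_y0=0*_y\lambda=\lambda,\qquad(-\lambda)*_y\lambda=0,\label{star2}\\
\mu*_y\lambda=\mu+\lambda+O(|\mu||\lambda|).\label{star3}
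\end{gather}
Indeed, \eqref{star1} follows from Lemma~\ref{pathlift} and reversibility of flows, \eqref{star2} from $B(\lambda,y)\lambda=\lambda$, and \eqref{star3} from \eqref{star2} and Taylor's theorem.

\begin{lemma}\label{fibers}
Let $Z_y$ be the linear subspace $\{\nu\in\R^n:X_\nu(y)=0\}$.
\begin{enumerate}
\item If $\mu\cdot y=\lambda\cdot y$, then $(-\lambda)*_y\mu\in Z_y$.
\item If $\nu\in Z_y$, then $(\lambda*_y\nu)\cdot y=\lambda\cdot y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $X_\nu$ is invariant under its own flow,
\[ \nu\cdot y-y=\Big(\int_0^1De_{t\nu}(y)\,dt\Big)X_\nu(y). \]
The matrix is close to the identity. Hence $\nu\cdot y=y$ if and only if $\nu\in Z_y$. Now apply \eqref{star1}.
\end{proof}

The dimension of $Z_y$ may vary wildly with $y$. This will not matter, because we only use the lemma to form weighted averages, by formulas that are smooth in all variables.

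\section{The group of a transverse model}\label{sec:group}

In this section we construct $J$ and prove that families of automorphisms with trivial image in $J$ can be cut off (Theorem~\ref{log}).

For a manifold $S$, let $\T_S$ be the pullback of $\T$ to $S\times\R^d$. It is generated by the vector fields on $S$ and the $X_i$.

\begin{defn}
An \textbf{admissible family} over $S$ is a germ along $S\times\{0\}$ of a smooth map $(s,y)\mapsto\phi_s(y)$, with $\phi_s(0)=0$, such that $(s,y)\mapsto(s,\phi_s(y))$ is a local diffeomorphism preserving $\T_S$.
\end{defn}

Admissible families over $S$ form a group, and each $\phi_s$ lies in $\Aut(\T)$. Locally in $S$, an admissible family satisfies
\begin{equation}\label{adm}
\partial_{s_j}\phi_s(y)=X_{a_j(s,y)}(\phi_s(y)),\qquad D\phi_s(y)X_\mu(y)=X_{\Lambda(s,y)\mu}(\phi_s(y))
\end{equation}
for some smooth $a_j$ and $\Lambda$. Conversely, a family of local diffeomorphisms fixing $0$ is admissible if it satisfies \eqref{adm} with $\Lambda$ invertible. For a germ $f:\R^d\to\R^n$ with $f(0)$ small, put
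\[ E(f)(y)\coloneqq f(y)\cdot y . \]
The derivative of $E(f)$ at $0$ is that of $e_{f(0)}$, so $E(f)$ is a germ of diffeomorphism.

\begin{lemma}\label{families}\leavevmode
\begin{enumerate}
\item If $f_s(y)$ is smooth in $(s,y)$ and $f_s(0)$ is small, then $E(f_s)$ is admissible.
\item If $\phi$ is admissible, then near any $s_0$ we have $\phi_s=E(f_s)\circ\phi_{s_0}$ with $f$ smooth and $f_{s_0}=0$.
\item If $\phi$ is admissible, there is a smooth $\kappa(s,\lambda,y)$, defined near $S\times\{0\}\times\{0\}$, with
\[ \phi_s(\lambda\cdot y)=\kappa(s,\lambda,y)\cdot\phi_s(y),\qquad\kappa(s,\lambda,y)=\Lambda(s,y)\lambda+O(|\lambda|^2). \]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), Lemma~\ref{variation} gives \eqref{adm} with $a_j=B\partial_{s_j}f$ and $\Lambda\mu=A\mu+B\,Df_s(y)X_\mu(y)$. At $y=0$ we have $\Lambda=A$, which is invertible. For (2), take coordinates with $s_0=0$ and apply Lemma~\ref{pathlift} to the curve $\phi_{ts}(y)$, for which $a(t)=\sum s_ja_j(ts,y)$. For (3), choose $\Lambda$ globally using a partition of unity on $S$. Then apply Lemma~\ref{pathlift} to the curve $\phi_s((t\lambda)\cdot y)$, for which $a(t)=\Lambda(s,(t\lambda)\cdot y)\lambda$.
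\end{proof}

By (1) and (2), admissibility is preserved under pullback by smooth maps $S'\to S$. Also, \eqref{star1} gives
\begin{equation}\label{Eprod}
E(f)\circ E(g)=E\big(y\mapsto f(E(g)(y))*_yg(y)\big),\qquad E(g)^{-1}=E(-g\circ E(g)^{-1}).
\end{equation}
So $N\coloneqq\{E(f):f(0)=0\}$ is a subgroup of $\Aut(\T)$. It is normal, because Lemma~\ref{families}(3) for a single automorphism $\theta$ gives
\begin{equation}\label{Econj}
\theta\circ E(f)\circ\theta^{-1}=E(g),\qquad g(\theta(y))=\kappa(f(y),y).
\end{equation}
This agrees with the description of $N$ in the introduction. Indeed, if $f(0)=0$, the isotopy $E(tf)$ is generated by a time-dependent vector field in $I\T$ by Lemma~\ref{variation}. The converse follows from Lemma~\ref{pathlift}.

\begin{defn}
The \textbf{group of $\T$} is $J\coloneqq\Aut(\T)/N$. The class of $\theta$ is denoted $[\theta]$, and $\lin:J\to\mathrm{GL}(d,\R)$ is the homomorphism $[\theta]\mapsto D\theta(0)$.
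\end{defn}

\begin{propn}\label{Lie}\leavevmode
\begin{enumerate}
\item For $f(0)$ and $g(0)$ small, $[E(f)]=[E(g)]$ if and only if $f(0)=g(0)$.
\item The group $J$ is a Lie group with chart $\lambda\mapsto[e_\lambda]$ at the identity. Its Lie algebra is $\g$ with the opposite bracket.
\item If $\phi$ is admissible, then $s\mapsto[\phi_s]$ is smooth. Locally, every smooth map to $J$ arises in this way.
\item If $\phi_t$ is admissible and $\phi_0=\id$, then $\partial_t\phi_t|_{t=0}$ belongs to $\T$, and its class in $\g$ is the velocity of $[\phi_t]$ at $0$.
\end{enumerate}
\end{propn}
\begin{proof}
By \eqref{Eprod}, $E(g)^{-1}E(f)=E(h)$ with $h(0)=(-g(0))*_0f(0)$. By \eqref{star1} and \eqref{star2}, this vanishes exactly when $f(0)=g(0)$. For (1), it remains to see that $E(h)=E(h')$ and $h'(0)=0$ force $h(0)=0$. Lemma~\ref{fibers} shows that $(-h'(y))*_yh(y)\in Z_y$ for all $y$. By \eqref{minimal}, its value $h(0)$ at the origin is zero.

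Thus $\lambda\mapsto[e_\lambda]$ is injective near $0$. In this parametrization, multiplication is $*_0$ and inversion is $\lambda\mapsto-\lambda$. By \eqref{Econj}, conjugation by $[\theta]$ is $\lambda\mapsto\kappa(\lambda,0)$. All these maps are smooth, so they define a Lie group structure on $J$. The adjoint action of $[\theta]$ is $\Lambda(0)$. For $\theta=e_\mu$ this is $\exp(-\operatorname{ad}\mu)$, which proves (2).

Writing $\phi_s=E(f_s)\circ\phi_{s_0}$, we get $[\phi_s]=[e_{f_s(0)}][\phi_{s_0}]$. This gives (4) and the first part of (3). A smooth map to $J$ has the local form $[e_{\lambda(s)}\circ\theta]$, which gives the second part.
\end{proof}

\begin{ex}\label{jets}
Let $\T=I^k\X$. Every diffeomorphism fixing $0$ preserves $\T$, and elements of $N$ have the same $k$-jet as the identity. Conversely, if $\theta$ has that $k$-jet, the isotopy $\id+t(\theta-\id)$ is generated by a vector field in $I^{k+1}\X=I\T$, so $\theta\in N$. Hence $J$ is the group of $k$-jets. For $k\geq2$, its identity component consists of the jets with trivial $(k-1)$-jet, and $\Out(\T)$ is the group of $(k-1)$-jets. For $d=1$, we recover the group $J^k_\R$ of \cite{Fra}.
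\end{ex}

We call an admissible family \textbf{null} if every $\phi_s$ belongs to $N$.

\begin{thm}\label{log}
If $\phi$ is a null family over any manifold $S$, there is a germ of smooth map $f$ along $S\times\{0\}$ with $f_s(0)=0$ and $\phi_s=E(f_s)$ for all $s$.
\end{thm}
\begin{proof}
Such germs $f$, along open subsets of $S$, form a sheaf. Near any $s_0$, Lemma~\ref{families}(2) and \eqref{Eprod} give $\phi_s=E(f_s)$ with $f_{s_0}(0)=0$. Proposition~\ref{Lie}(1) then forces $f_s(0)=0$ for $s$ near $s_0$. So the sheaf has local sections. Given two sections $f^0,f^1$ and a function $\chi$, put
\[ f_s(y)=f^0_s(y)*_y\Big(\chi(s)\big((-f^0_s(y))*_yf^1_s(y)\big)\Big). \]
This is defined near $y=0$ and vanishes at $y=0$. By Lemma~\ref{fibers}, $E(f_s)=\phi_s$. By \eqref{star1} and \eqref{star2}, $f=f^i$ where $\chi=i$. Now apply Lemma~\ref{patch}.
\end{proof}

\begin{cor}\label{globallift}
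The sheaf of null families over $S$ admits interpolation. Every smooth map $S\to J$ is induced by an admissible family.
\end{cor}
\begin{proof}
Two admissible families inducing the same map to $J$ satisfy $\phi^1=E(f)\circ\phi^0$, with $f$ as in Theorem~\ref{log}. The family $E(\chi f)\circ\phi^0$ induces the same map and interpolates between them. The second assertion now follows from Proposition~\ref{Lie}(3) and Lemma~\ref{patch}.
\end{proof}

\section{The principal bundle of a leaf}\label{sec:bundle}

Let $\F$ be a $\T$-foliation along $L\subseteq M$. In this section we define $P(\F)$ and compare it with the holonomy groupoid.

Fix a retraction $\pi$ of a neighbourhood of $L$ onto $L$. If $p$ is a $\T$-submersion, then $(\pi,p)$ is a local diffeomorphism to $L\times\R^d$ carrying $\F$ to $\T_L$. Therefore the other $\T$-submersions along the same open subset of $L$ are exactly the maps
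\[ (\phi p)(z)\coloneqq\phi_{\pi(z)}(p(z)), \]
where $\phi$ is a uniquely determined admissible family.

\begin{defn}
Two $\T$-submersions at $x$ are \textbf{equivalent} if $p'(z)=f(z)\cdot p(z)$ near $x$, for some smooth $f$ with $f(x)=0$.
\end{defn}

\begin{lemma}\label{equiv}
The submersions $p$ and $\phi p$ are equivalent at $x$ if and only if $\phi_x\in N$.
\end{lemma}
\begin{proof}
If they are equivalent, restriction to $\pi^{-1}(x)$ shows that $\phi_x\in N$. If $\phi_x\in N$, then Lemma~\ref{families}(2) and \eqref{Eprod} give $\phi_s=E(f_s)$ near $x$, with $f_x(0)=0$.
\end{proof}

So we have an equivalence relation, which does not depend on $\pi$. Let $P(\F)$ be the set of classes $[p]_x$, for $x\in L$. The formula $[\theta][p]_x=[\theta\circ p]_x$ defines a free and transitive action of $J$ on each fiber, and
\begin{equation}\label{transition}
[\phi p]_x=[\phi_x][p]_x .
\end{equation}
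By Proposition~\ref{Lie}(3), the sections $[p]:x\mapsto[p]_x$ have smooth transition functions. They make $P(\F)$ a smooth principal $J$-bundle, and every smooth section is locally of this form. An isomorphism $\Theta$ of germs of foliations induces the bundle isomorphism
\[ P(\Theta):[p]_x\mapsto[p\circ\Theta^{-1}]_{\Theta(x)}. \]
Note also that $dp_x$ depends only on $[p]_x$, and that it transforms by $\lin$ under the action of $J$.

\begin{defn}
The \textbf{holonomy invariant} of $\F$ along $L$ is the isomorphism class of $P(\F)$. For connected $L$, its \textbf{monodromy} $h(\F)\in[\pi_1(L),\Out(\T)]$ is the class of the covering $P(\F)/J_0$.
\end{defn}

For $\T=\langle y^k\frac{d}{dy}\rangle$, the map $[p]_x\mapsto j^k_x(p)$ identifies $P(\F)$ with the bundle $P^k(\F)$ of \cite{Fra}, and $h(\F)$ with the invariant defined there.

Assume $L$ is a leaf. Fix $[p]_x$, let $P_0$ be its component in $P(\F)$, and let $H\subseteq J$ be the stabilizer of $P_0$. Then $H$ is an open subgroup, $P_0$ is a principal $H$-bundle, and $H/J_0$ is the image of the monodromy.

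\begin{propn}\label{holgroup}
The map $\theta\mapsto[p\circ\theta^{-1}]_{\theta(x)}$ induces a homeomorphism from the source fiber $G(\F)_x$ onto $P_0$. The holonomy group at $x$ is isomorphic to $H$ as a topological group.
\end{propn}
\begin{proof}
Take coordinates $(s,y)$ centred at $x$ with $p=y$. The fields $\partial_{s_j}$ and $X_i$ represent a basis of $\F/I_x\F$. By (H1), the null germs at $x$ are the automorphisms
\[ (s,y)\mapsto(s+\xi(s,y),\,f(s,y)\cdot y),\qquad\xi(0,0)=0,\quad f(0,0)=0. \]
So an automorphism $\theta$ fixing $x$ is null exactly when $[p\circ\theta]_x=[p]_x$. Our map is therefore well defined and injective on the arrows of $G_{\mathrm{full}}(\F)$ from $x$ to $L$. It is onto $P(\F)$, since every $\T$-submersion is the second coordinate of a chart carrying $\F$ to a product.

Given $\theta$, take such a chart at $\theta(x)$ with $y=p\circ\theta^{-1}$. The arrow $\exp(\sum\xi_j\partial_{s_j}+X_\lambda)\circ\theta$ is sent to $[e_{-\lambda}][y]_\xi$. As $(\xi,\lambda)$ varies, this is a chart of $P(\F)$. By (H2) our map is a homeomorphism, and by (H3) it sends $G(\F)_x$ onto $P_0$. The isomorphism of groups is $\theta\mapsto g$, where $[p\circ\theta]_x=g[p]_x$.
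\end{proof}

\section{Completeness of the holonomy invariant}\label{sec:complete}

We now show that every isomorphism of bundles comes from an isomorphism of foliations.

\begin{thm}\label{complete}
For $i=1,2$, let $\F_i$ be a $\T$-foliation along $L\subseteq M_i$, and let $\pi_i$ be a retraction of a neighbourhood onto $L$. Let $\alpha:P(\F_1)\to P(\F_2)$ be an isomorphism covering $\id_L$. Then there is a diffeomorphism $\Theta$ between neighbourhoods of $L$ such that
\[ \Theta|_L=\id,\qquad\pi_2\circ\Theta=\pi_1,\qquad\Theta_*\F_1=\F_2,\qquad P(\Theta)=\alpha. \]
\end{thm}
\begin{proof}
The germs with these four properties, along open subsets of $L$, form a sheaf. Over a small open set $U$, choose $\T$-submersions $p_i$ for $\F_i$ with $\alpha[p_1]=[p_2]$. The germs with the first three properties correspond bijectively to admissible families, by $p_2\circ\Theta=\phi p_1$. By \eqref{transition}, the fourth property says that $\phi$ is null. So over $U$ our sheaf is isomorphic to the sheaf of null families. It has a section, and admits interpolation by Corollary~\ref{globallift}. Lemma~\ref{patch} gives a global section. This is a local diffeomorphism along $L$ that is the identity on $L$, hence a diffeomorphism on a smaller neighbourhood.
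\end{proof}

The case of a diffeomorphism between two different leaves follows by using it to identify them.

\section{Range of the holonomy invariant}\label{sec:range}

In this section we complete the classification by realizing every bundle.

\begin{thm}\label{range}
Let $P\to L$ be a principal $J$-bundle, and let $V\to L$ be the vector bundle associated to it by $\lin$. There is a $\T$-foliation $\F$ along the zero section of $V$ with $P(\F)\cong P$.
\end{thm}
\begin{proof}
Each $\sigma\in P_x$ determines a linear isomorphism $\bar\sigma:V_x\to\R^d$, with $\overline{g\sigma}=\lin(g)\bar\sigma$. For $U\subseteq L$ open, consider the pairs $(\F,\alpha)$ where $\F$ is a germ of $\T$-foliation along $U\subseteq V$, and $\alpha:P(\F)\to P|_U$ is an isomorphism over $\id_U$ satisfying
\begin{equation}\label{frame}
\overline{\alpha[p]_x}=dp_x|_{V_x}.
\end{equation}
These pairs form a sheaf on $L$. A local section $\sigma$ of $P$ gives such a pair: take $p=\bar\sigma$, $\F=p^{-1}(\T)$ and $\alpha[p]=\sigma$.

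Let $(\F_0,\alpha_0)$ and $(\F_1,\alpha_1)$ be pairs over $U$. Theorem~\ref{complete} gives a fiber-preserving germ $\Theta$ with $\Theta_*\F_0=\F_1$ and $\alpha_1\circ P(\Theta)=\alpha_0$. By \eqref{frame}, the fiber derivative of $\Theta$ along $U$ is the identity. Hence, for any smooth $\chi:U\to[0,1]$,
\[ \Theta_\chi(v)=v+\chi(x)(\Theta(v)-v),\qquad v\in V_x, \]
is a germ of diffeomorphism whose fiber derivative along $U$ is also the identity. The pair $\big((\Theta_\chi)_*\F_0,\ \alpha_0\circ P(\Theta_\chi)^{-1}\big)$ satisfies \eqref{frame} and interpolates between the given pairs. Lemma~\ref{patch} finishes the proof.
\end{proof}

\section{Lifting compact groups}\label{sec:lift}

This section is devoted to the following result.

\begin{thm}\label{lift}
Let $K$ be a compact Lie group and $\rho:K\to J$ a smooth homomorphism. There is an admissible family $\phi$ over $K$ such that $[\phi_k]=\rho(k)$ and $\phi_{kl}=\phi_k\circ\phi_l$ for all $k,l\in K$. After a change of coordinates tangent to the identity, $\phi_k=\lin(\rho(k))$.
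\end{thm}

The last assertion follows from the first by Bochner's argument: the map $\int_K\lin(\rho(k))^{-1}\phi_k\,dk$ is the required change of coordinates. Here and below, Haar measure has total mass one.

To prove the first assertion, we repeatedly replace $\phi_k$ by an average over $h\in K$ of the maps $\phi_{kh}\circ\phi_h^{-1}$. The average is taken on coefficients in $\R^n$. We keep track of a coefficient for the error, and never need to recover it from the error itself.

\subsection{The initial approximation}

Choose linear coordinates in which $\lin\circ\rho$ is orthogonal. By Corollary~\ref{globallift}, some admissible family $\varphi$ induces $\rho$. Let $\kappa$ be as in Lemma~\ref{families}(3) for $\varphi$. The family $\varphi_{kl}\circ\varphi_l^{-1}\circ\varphi_k^{-1}$ over $K\times K$ is null. By Theorem~\ref{log} and compactness, there is a smooth map $F$ with
\[ \varphi_{kl}(\varphi_l^{-1}(y))=F(k,l,y)\cdot\varphi_k(y),\qquad F(k,l,0)=0, \]
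for all $k,l$ and all $y$ in a fixed ball.

Now replace the coordinate $y$ by $y/\epsilon$. The four \emph{structure maps} $\lambda\cdot y$, $\mu*_y\lambda$, $\varphi_k(y)$ and $\kappa(k,\lambda,y)$ become
\[ \epsilon^{-1}(\lambda\cdot\epsilon y),\qquad\mu*_{\epsilon y}\lambda,\qquad\epsilon^{-1}\varphi_k(\epsilon y),\qquad\kappa(k,\lambda,\epsilon y), \]
and we keep the old names for them. There is $\delta_0>0$ such that, for all small $\epsilon$, they are defined for $|\lambda|,|\mu|\leq\delta_0$ and $|y|\leq10$, with every $C^r$ norm bounded independently of $\epsilon$. Their identities and Lemma~\ref{fibers} remain valid in this range. As $\epsilon\to0$, we have $\varphi_k\to\lin(\rho(k))$ and $F\to0$ in every $C^r$ norm. Below, $C$, $C_r$ and implied constants are independent of $\epsilon$ and of the pair $(u,f)$.

A \textbf{pair} consists of smooth maps $u:K\times\R^d\to\R^n$ and $f:K\times K\times\R^d\to\R^n$ that vanish for $y=0$ and for $|y|\geq2$. Norms include derivatives in the $K$ variables. Put
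\[ \phi_k(y)=u(k,y)\cdot\varphi_k(y),\qquad\omega_u(y)=\max_k|\phi_k(y)|,\qquad M_r(u,f)=1+\|u\|_r+\|f\|_r . \]
We call the pair \textbf{small} if $\|u\|_1,\|f\|_1\leq\delta$. Here we fix $\delta\ll\delta_1\ll\delta_0$, independently of $\epsilon$. For a small pair, all coefficient vectors constructed below are $O(\delta)$. For small $\delta$ and $\epsilon$, the maps $\phi_k$, the maps $\phi'_k$ below, and the flows of these coefficient vectors fix $0$ and are $C^1$-close to isometries on $|y|\leq6$. Their inverses are then defined on $|y|\leq5$, and all points that occur lie in $|y|\leq4$.

For $R\leq\frac12$, a pair is \textbf{valid to radius $R$} if
\begin{equation}\label{valid}
\phi_{kl}(\phi_l^{-1}(y))=f(k,l,y)\cdot\phi_k(y)\qquad\text{for all }k,l\in K
\end{equation}
whenever $|y|\leq4$ and $\omega_u(y)\leq R$. Such points satisfy $|y|\leq1$. We use the sublevel sets of $\omega_u$ in place of balls because they are almost invariant. Fix a cutoff $\chi$ equal to $1$ on $|y|\leq1$ and supported in $|y|<2$. The pair $(0,\chi F)$ is valid to radius $\frac12$.

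\subsection{The averaging step}

Given a small pair $(u,f)$, define
\[ g(k,y)=\int_Kf(k,h,y)\,dh,\qquad u'(k,y)=g(k,y)*_{\varphi_k(y)}u(k,y). \]
The maps associated to $u'$ are $\phi'_k(y)=g(k,y)\cdot\phi_k(y)$. Put
\[ a(k,h,y)=f(k,h,y)*_{\phi'_k(y)}(-g(k,y)). \]
At any $y$ where \eqref{valid} holds, we then have
\begin{equation}\label{valida}
\phi_{kh}(\phi_h^{-1}(y))=a(k,h,y)\cdot\phi'_k(y).
\end{equation}

Now fix $k,l\in K$ and $|z|\leq2$. Write $w=\phi'_k(z)$ and $y=(\phi'_l)^{-1}(z)$. For $|\lambda|\leq\delta_1$, put
\[ \kappa'(k,\lambda,z)=u'(k,\lambda\cdot z)*_w\big(\kappa(k,\lambda,z)*_w(-u'(k,z))\big). \]
By \eqref{star1} and \eqref{star2},
\begin{equation}\label{kappaprime}
\phi'_k(\lambda\cdot z)=\kappa'(k,\lambda,z)\cdot w,\qquad\kappa'(k,0,z)=0 .
\end{equation}
For $h\in K$, define
\begin{gather*}
a_1=a(l,h,y),\qquad a_2=a(k,lh,a_1\cdot z),\qquad a_3=a(kl,h,y),\\
b(h)=(-a_3)*_w\big(a_2*_w\kappa'(k,a_1,z)\big).
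\end{gather*}
Finally, with $1$ denoting the identity of $K$, put
\begin{equation}\label{beta}
\beta=b(1)*_w\int_K\big((-b(1))*_wb(h)\big)\,dh,\qquad f'(k,l,z)=\chi(z)\beta .
\end{equation}
Every one of these coefficients vanishes at the origin, so $(u',f')$ is a pair.

\begin{lemma}\label{step}
Let $(u,f)$ be a small pair and put $\eta=\|f\|_0$. Then:
\begin{enumerate}
\item $M_r(u',f')\leq C_rM_r(u,f)$ for every $r\geq1$.
\item $\|u'-u\|_0\leq C\eta$.
\item $\|f'\|_0\leq CM_2(u,f)\,\eta^{3/2}$.
\item If $(u,f)$ is valid to radius $R$, then $(u',f')$ is valid to radius $R-C\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Abbreviate $M_r=M_r(u,f)$. Each map above is built from $u$, $f$, $\chi$, the structure maps and the group law of $K$. The construction uses a fixed finite number of compositions, integrations over $K$, and the inversion of $(l,y)\mapsto(l,\phi'_l(y))$. No derivative is taken. All these maps are bounded in $C^1$, so (T2) and (T3) bound their $C^r$ norms by $C_rM_r$. This proves (1), and also gives
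\[ \|a\|_2\leq CM_2,\qquad\|\kappa'\|_1\leq C,\qquad\|\kappa'\|_2\leq CM_2 . \]
Statement (2) follows from \eqref{star3}.

For (3), note that $a=f-g+O(\eta^2)$ by \eqref{star3}. Hence
\begin{equation}\label{meanzero}
\|a\|_0\leq C\eta,\qquad\int_Ka(\,\cdot\,,h,\,\cdot\,)\,dh=O(\eta^2).
\end{equation}
By (T1), $\|a\|_1\leq CM_2^{1/2}\eta^{1/2}$. Since $|a_1\cdot z-z|\leq C\eta$, it follows that
\[ a_2=a(k,lh,z)+O(M_2^{1/2}\eta^{3/2}). \]
Let $\Lambda'=\partial_\lambda\kappa'(k,0,z)$, a bounded matrix that does not depend on $h$. Then $\kappa'(k,a_1,z)$ is $O(\eta)$ and equals $\Lambda'a_1+O(M_2\eta^2)$. Applying \eqref{star3} again, we find that $b(h)=O(\eta)$ and
\[ b(h)=-a(kl,h,y)+a(k,lh,z)+\Lambda'a(l,h,y)+O(M_2\eta^{3/2}). \]
The points $y$ and $z$ do not depend on $h$. By \eqref{meanzero} and invariance of Haar measure, each of the three main terms has integral $O(\eta^2)$. Since $\beta=\int_Kb(h)\,dh+O(\eta^2)$, this proves (3).

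For (4), suppose $\omega_{u'}(z)\leq R-C_*\eta$, with $C_*$ to be chosen. Then $|z|\leq1$, so $\chi(z)=1$. The function $\omega_u$ is $2$-Lipschitz, and $|\omega_u-\omega_{u'}|\leq C\eta$. For large $C_*$, it follows that $\omega_u(z)\leq R$ and $\omega_u(a_1\cdot z)\leq R$. Equation \eqref{valid} at $z$ gives
\[ \omega_u(\phi_l^{-1}(z))\leq\omega_u(z)+C\eta . \]
Also $|y-\phi_l^{-1}(z)|\leq C\eta$, because $|\phi_l(y)-\phi'_l(y)|\leq C\eta$. Enlarging $C_*$, we get $\omega_u(y)\leq R$.

Thus \eqref{valida} holds at $y$ and at $a_1\cdot z$. It gives
\begin{align*}
\phi_{lh}(\phi_h^{-1}(y))&=a_1\cdot z,\\
\phi_{klh}(\phi_{lh}^{-1}(a_1\cdot z))&=a_2\cdot\phi'_k(a_1\cdot z),\\
\phi_{klh}(\phi_h^{-1}(y))&=a_3\cdot\phi'_{kl}(y).
\end{align*}
By the first equation, the other two have the same left side. Using \eqref{kappaprime}, we conclude that
\[ \phi'_{kl}(y)=b(h)\cdot w\qquad\text{for every }h\in K. \]
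By Lemma~\ref{fibers}(1), the integrand in \eqref{beta} lies in the linear space $Z_w$, and so does its integral. Lemma~\ref{fibers}(2) now gives $\beta\cdot w=b(1)\cdot w=\phi'_{kl}(y)$. This is \eqref{valid} for $(u',f')$ at $z$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{lift}]
Start from $(u_0,f_0)=(0,\chi F)$, and let $(u_{j+1},f_{j+1})=(u_j',f_j')$ as long as $(u_j,f_j)$ is small. Fix $D\geq2$ exceeding the constants $C$ and $C_2$ of Lemma~\ref{step}. Put $\tau_j=\tau^{(5/4)^j}$, where $\tau>0$ is small enough that $D^{j+2}\tau_j^{1/4}\leq1$ for all $j$. Choose $\epsilon$ so that $\|f_0\|_2\leq\min(\tau,\delta)$.

We claim that, if $\tau$ is small enough, every pair $(u_j,f_j)$ is small and
\[ M_2(u_j,f_j)\leq D^{j+1},\qquad\|f_j\|_0\leq\tau_j . \]
Suppose this holds up to $j$. Lemma~\ref{step} gives $M_2(u_{j+1},f_{j+1})\leq D^{j+2}$ and
\[ \|f_{j+1}\|_0\leq D^{j+2}\tau_j^{3/2}\leq\tau_{j+1}. \]
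By (T1) and Lemma~\ref{step}(2), both $\|f_{i+1}\|_1$ and $\|u_{i+1}-u_i\|_1$ are at most $C(D^{i+2}\tau_i)^{1/2}$ for $i\leq j$. The sum of these bounds over all $i\geq0$ tends to $0$ with $\tau$. If it is less than $\delta$, then $(u_{j+1},f_{j+1})$ is small, and the claim follows. We also take $\tau$ small enough that, by Lemma~\ref{step}(4), every pair is valid to radius $\frac14$.

For any $r$, Lemma~\ref{step}(1) gives $M_{2r}(u_j,f_j)\leq C_{2r}^{\,j}M_{2r}(u_0,f_0)$. So these norms grow at most exponentially, while $\tau_j$ decays faster than any exponential. By (T1),
\[ \sum_j\|u_{j+1}-u_j\|_r<\infty . \]
Hence $u_j$ converges in $C^\infty$ to a map $u$ with $u(k,0)=0$. The family $\phi_k(y)=u(k,y)\cdot\varphi_k(y)$ is admissible by Lemma~\ref{families}(1), and $[\phi_k]=[\varphi_k]=\rho(k)$. For $|y|\leq\frac18$, equation \eqref{valid} holds at every stage. Since $f_j\to0$, in the limit we get $\phi_{kl}(\phi_l^{-1}(y))=\phi_k(y)$.
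\end{proof}

\section{Reducing the structure group}\label{sec:reduce}

Theorem~\ref{lift} controls the topology of $J$. In this section we use it to simplify the classification.

\begin{cor}\label{linred}
The kernel of $\lin$ has no nontrivial compact subgroup, so its identity component $U$ is contractible. Germs of $\T$-foliations along $L$ are classified by principal $J/U$-bundles, and $\lin$ is injective on the Lie algebra of $J/U$.
\end{cor}
\begin{proof}
A compact subgroup of the kernel lifts to an action conjugate to its linear part, which is trivial. So the subgroup is trivial, and $U$ is contractible by (L1). The projection $J\to J/U$ is then a homotopy equivalence. Apply (L2) and Theorems~\ref{complete} and \ref{range}.
\end{proof}

\begin{thm}\label{monodromy}
The following conditions on a transverse model $\T$ are equivalent.
\begin{enumerate}
\item $\T$ contains no rotation.
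\item $J_0$ is contractible.
\item For every connected $L$, the map $\F\mapsto h(\F)$ is a bijection from the isomorphism classes of germs of $\T$-foliations along $L$ to $[\pi_1(L),\Out(\T)]$.
\item Every $\T$-foliation along $L=S^2$ or $L=S^4$ is isomorphic, near $L$, to the product $\T_L$.
\end{enumerate}
They hold whenever $d=1$, and whenever all elements of $\T$ vanish to second order.
\end{thm}
\begin{proof}
If $J_0$ is not contractible, it contains a circle by (L1). Lift this circle using Theorem~\ref{lift}. By Proposition~\ref{Lie}(4), the generator of the lifted action is a rotation in $\T$. So (1) implies (2). If (2) holds, then $J\to\Out(\T)$ is a homotopy equivalence, and (3) follows from (L2) and Theorems~\ref{complete} and \ref{range}. Clearly (3) implies (4).

Suppose $Y\in\T$ is a rotation. Its flow is an admissible family, by Lemmas~\ref{pathlift} and \ref{families}(1) for small times and by the group law in general. It therefore induces a homomorphism $S^1\to J_0$. The linear part of this circle action is nontrivial, by Bochner's argument. So a maximal compact subgroup of $J_0$ is nontrivial. A nontrivial compact connected Lie group has $\pi_1\neq0$ or $\pi_3\neq0$. By (L1) and the clutching construction, there is a nontrivial $J$-bundle over $S^2$ or $S^4$. Theorem~\ref{range} realizes it, whereas $P(\T_L)$ is trivial. So (4) implies (1).

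Finally, a rotation has a nonzero linear part, and that part generates a linear circle action. This is impossible in the last two cases of the statement.
\end{proof}

By Example~\ref{jets}, the models $I^k\X$ with $k\geq2$ give back the classifications of \cite{Fra} and \cite{BPW}. The model $\T=0$ gives back the regular case.

\begin{ex}\label{spiralex}
Consider the models in \eqref{spiral}. The first is generated by a multiple of a rotation, and $J_0=S^1$. Every oriented Euclidean plane bundle over $S^2$ carries a foliation with this model, generated by the rotation and the horizontal lifts for a metric connection. Infinitely many of these germs are distinguished by their normal bundles.

Let $Y$ be the second generator. If $hY$ were a rotation, its linear part would be nonzero, so $h(0)\neq0$. But then $r$ would be strictly monotone along its nonconstant orbits near $0$, which is absurd. So $J_0=\R$, and the product is the only germ with this model along any simply connected leaf.
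\end{ex}

\section{Normal forms and linearization}\label{sec:lin}

We finish by combining the classification with the lifting theorem.

Let $K\subseteq J$ be a compact subgroup. By Theorem~\ref{lift}, we may choose coordinates in which $k\mapsto\lin(k)$ is an admissible family inducing the inclusion. Given a principal $K$-bundle $Q\to L$, let $V$ be the associated vector bundle with fiber $\R^d$. Local sections $\sigma$ of $Q$ give fiberwise linear submersions $\bar\sigma$ from open subsets of $V$ to $\R^d$, and any two differ by an admissible family. So the foliations $\bar\sigma^{-1}(\T)$ glue to a $\T$-foliation $\T_Q$ along the zero section. By \eqref{transition}, $P(\T_Q)\cong J\times_KQ$.

\begin{thm}\label{normalform}
Let $L$ be an embedded leaf of $\F$ whose holonomy group $H$ has finitely many components, as happens when $\pi_1(L)$ is finite. Let $K$ be a maximal compact subgroup of $H$. Then $\F$ is isomorphic near $L$ to $\T_Q$, for a principal $K$-bundle $Q\to L$.
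\end{thm}
\begin{proof}
By Proposition~\ref{holgroup} and (L1), the $H$-bundle $P_0\subseteq P(\F)$ reduces to a $K$-bundle $Q$. Then $P(\F)\cong P(\T_Q)$, and Theorem~\ref{complete} applies.
\end{proof}

The \textbf{linearization} of $\F$ along $L$ is the foliation of the normal bundle generated by the linear parts of the elements of $\F$ \cite[Section~4]{AZ}.

\begin{thm}\label{reeb}
Let $L$ be an embedded leaf of a singular foliation $\F$, with compact holonomy group. Then $\F$ is isomorphic near $L$ to its linearization, by a diffeomorphism fixing $L$ pointwise. If $L$ is also compact, it has arbitrarily small saturated neighbourhoods in which every leaf is compact.
\end{thm}
\begin{proof}
In Theorem~\ref{normalform} we may take $K=H$ and $Q=P_0$. Since $H$ is open in $J$, Proposition~\ref{Lie}(4) shows that the infinitesimal generators of its linear action belong to $\T$ and span $\T/I\T$. By Nakayama's lemma they generate $\T$. So $\T_Q$ is generated by fiberwise linear vector fields and equals its own linearization. The isomorphism with $\F$ identifies the normal bundles and the linearizations, which proves the first assertion.

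The leaves of the linear model are the images in $V$ of the sets $P_0\times J_0v$, for $v\in\R^d$. If $L$ is compact, these are compact, and the disc bundles of an $H$-invariant inner product are unions of them. Small disc bundles give the required neighbourhoods.
\end{proof}

\begin{cor}\label{levi}
Let $\T$ be a transverse model and $\mathfrak k\subseteq\g$ a semisimple subalgebra of compact type.
\begin{enumerate}
\item There is a Lie algebra homomorphism $\mathfrak k\to\T$ lifting the inclusion. In suitable coordinates, its image consists of linear vector fields.
\item If $\mathfrak k=\g$, then $\T$ is linearizable. Moreover, every $\T$-foliation along a connected $L$ with finite fundamental group is linearizable around $L$.
\end{enumerate}
\end{cor}
\begin{proof}
The simply connected group $K$ integrating the opposite of $\mathfrak k$ is compact. By Proposition~\ref{Lie}(2), the inclusion integrates to a homomorphism $K\to J$. The generators of the action given by Theorem~\ref{lift} prove (1), by Proposition~\ref{Lie}(4). If $\mathfrak k=\g$, then $J_0$ is compact. When $\pi_1(L)$ is finite, so is $H/J_0$, and Theorem~\ref{reeb} applies. This includes the case where $L$ is a point.
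\end{proof}

\begin{rmk}
In Theorem~\ref{reeb}, it is not enough that the \emph{linear} holonomy group $\lin(H)$ be compact. For the second model in \eqref{spiral}, the leaf $\{0\}$ has $H=\R$ and $\lin(H)=\mathrm{SO}(2)$. The nearby leaves are spirals, while those of the linearization are circles.
\end{rmk}

\end{document}
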